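\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\majt}{\mathbf{maj}}
\newcommand{\indt}{\mathbf{ind}}
\newcommand{\lev}{\mathbf{lev}}
\newcommand{\Fl}{\widetilde{\mathcal{F}l}}
\newcommand{\Sp}{\widetilde{\mathcal{S}}}
\newcommand{\hbm}{\overline{H}}
\newcommand{\What}{\widehat{W}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\sch}{sch}
\DeclareMathOperator{\maj}{maj}
\DeclareMathOperator{\dinv}{dinv}
\DeclareMathOperator{\sort}{sort}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\gr}{gr}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
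\newtheorem*{corA}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Straightening relations and double coinvariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Carlsson and Oblomkov on the descent
filtration of the double coinvariant algebra $DR_n$. The theorem provides a
monomial basis, describes the subquotients as principal ideals in the ordinary
coinvariant algebra, and identifies the filtration with a geometric one on an
affine Springer fiber. Our proof rests on an explicit family of elements of the
diagonal ideal, which shows directly that the monomials span. The basis and the
subquotients are obtained with no geometry and without assuming Haiman's
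dimension formula. That formula, and the Haglund--Loehr formula for the Hilbert
series, thereby receive elementary proofs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $n\geq 2$, and write $\bx=(x_1,\dots,x_n)$, $\by=(y_1,\dots,y_n)$. The
subject of this paper is the double coinvariant algebra
\[
DR_n=\C[\bx,\by]/I,\qquad
I=\big\langle p_{r,s}:(r,s)\neq(0,0)\big\rangle,\qquad
p_{r,s}=\sum_{j=1}^n x_j^ry_j^s .
\]
Its one-variable analogue $R_n(\bx)=\C[\bx]/\langle p_{r,0}:r\geq1\rangle$ has
dimension $n!$. Haiman \cite{Haiman} used the Hilbert scheme of points in the
plane to show that $\dim DR_n=(n+1)^{n-1}$, and Gordon \cite{Gordon} obtained
the lower bound from the rational Cherednik algebra. Haglund and Loehr
\cite{HL} predicted that the bigraded dimension is
\begin{equation}\label{eq:HL}
\sum_{\tau\in S_n}t^{\maj(\tau)}\prod_{i=1}^n[\sch_i(\tau)]_q ,
\qquad [k]_q=1+q+\dots+q^{k-1},
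\end{equation}
where the \emph{schedule numbers} $\sch_i(\tau)$ are recalled in
Section~\ref{sec:sched}. This follows by combining \cite{Haiman} with the
Shuffle Theorem \cite{CM}.

Carlsson and Oblomkov \cite{CO} found a basis of $DR_n$ that explains
\eqref{eq:HL}, by studying the affine Springer fiber $\Sp=\Sp_{n,n+1}$ inside
the affine flag variety $\Fl$. They let $x_i$ act on Borel--Moore homology by a
Chern class, and $y_i$ by $z_i-1$, where $z_i$ is a translation in the extended
affine Weyl group. Let $\Delta_n$ be the class of the finite flag variety, which
lies in $\Sp$, and let $\iota:\Sp\to\Fl$ be the inclusion. The definitions are
in Section~\ref{sec:geo}. Their first theorem can be stated as follows.

\begin{thmA}[\cite{CO}]\leavevmode
\begin{enumerate}[a)]
\item The operators $x_i,y_i$ act on $\hbm_*(\Sp)$, compatibly with $\iota_*$,
and $f\mapsto f\Delta_n$ is an isomorphism $DR_n\cong\hbm_*(\Sp)$.
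\item They also make $\hbm_*(\Fl)$ a $DR_n$-module, and $\iota_*$ is injective.
\end{enumerate}
\end{thmA}

Their main theorem concerns the \emph{descent order} of Garsia and Stanton
\cite{GS} on compositions $\ba\in\Z_{\geq0}^n$. To compare two compositions in
this order, one first compares their decreasing rearrangements $\sort(\ba)$
lexicographically, and breaks ties by comparing the compositions themselves
lexicographically. Put
\[
F_\ba=\sum_{\bb\leq_{des}\ba}\C[\bx]\,\by^\bb\subset DR_n,\qquad
F_{<\ba}=\sum_{\bb<_{des}\ba}\C[\bx]\,\by^\bb,\qquad
G_\ba=F_\ba/F_{<\ba}.
\]
Let $Y(\ba)\subset\Sp$ be the union of the cells of index at most $\ba$ (see
Section~\ref{sec:geoproof}), and let $\majt(\tau)$ be the exponent vector of the
descent monomial $\prod_{i:\tau_i>\tau_{i+1}}y_{\tau_1}\cdots y_{\tau_i}$.

\begin{thmB}[\cite{CO}]\leavevmode
\begin{enumerate}[a)]
\item The subset $Y(\ba)$ is closed, its homology injects into $\hbm_*(\Sp)$,
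and the isomorphism of Theorem A carries $F_\ba$ onto $\hbm_*(Y(\ba))$.
\item If $\ba=\majt(\tau)$, the monomials
\[
\by^{\majt(\tau)}x_{\tau_1}^{k_1}\cdots x_{\tau_n}^{k_n},\qquad
0\leq k_i<\sch_i(\tau),
\]
are a basis of $G_\ba$. For all other $\ba$ we have $G_\ba=0$. As $\tau$ runs
over $S_n$, these monomials therefore form a basis of $DR_n$.
\item As a $\C[\bx]$-module, $G_{\majt(\tau)}$ is isomorphic to the ideal of
$R_n(\bx)$ generated by
\[
f_\tau=x_{\tau_1}\cdots x_{\tau_{n-\ell}}
\prod_{i=1}^n\ \prod_{j=i+\sch_i(\tau)+1}^n(x_{\tau_i}-x_{\tau_j}),
\]
where $\ell$ is the length of the last run of $\tau$.
\end{enumerate}
\end{thmB}

The proof in \cite{CO}, which is the only earlier one we know, passes through
Theorem A. It takes from \cite{Haiman} both the dimension of $DR_n$ and an
injectivity statement for the Procesi bundle. It then uses affine Schubert
calculus, and the equivariant cohomology of regular nilpotent Hessenberg
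varieties, to prove that the monomials are independent.

We prove instead that they span. Suppose that a polynomial $P(\xi)$ with
coefficients in $\C[\bx]$ vanishes at $\xi=x_l$ for every $l$ outside a set
$S\subset\{1,\dots,n\}$. Then
\begin{equation}\label{eq:key}
\sum_{C\subset S,\ |C|=k}\Big(\sum_{j\in C}P(x_j)\Big)\prod_{j\in C}y_j\ \in\ I
\end{equation}
for all $k\geq1$, by a two-line computation. After multiplication by a suitable
monomial, \eqref{eq:key} has leading term $\by^\ba$ in the descent order, and
the leading coefficients turn out to be all the relations of $G_\ba$. This gives
$\dim DR_n\leq(n+1)^{n-1}$. The opposite inequality comes from an explicit module
with one basis vector for each parking function. Parts b) and c) of Theorem B
follow at once, and with them:

\begin{corA}
The dimension of $DR_n$ is $(n+1)^{n-1}$, and its bigraded dimension is
\eqref{eq:HL}.
\end{corA}

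Geometry is needed only for the statements that mention it. Theorems A a) and
B a) follow from the affine paving of $\Sp$ and localization, by comparing
dimensions. For completeness we also derive Theorem A b). Its injectivity
assertion is the one place where we use a result of \cite{Haiman}, as does
\cite{CO}, and nothing else depends on it. We do not treat the affine bundle
structure on the strata of $\Sp$ (Theorem C of \cite{CO}), or the refinement of
the basis for Young subgroups.

The new ingredient is the use of \eqref{eq:key} in
Proposition~\ref{prop:straighten}; we know of no earlier elementary proof of the
upper bound. It extends Allen's straightening \cite{Allen} in $R_n(\by)$, and it
is parallel to the way Rhoades and Wilson \cite{RW} bound superspace coinvariants
by complete intersections. The other ingredients are adaptations of known
arguments, which we prove in the form we need. The rings of
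Section~\ref{sec:hess} and their monomial bases come from Harada, Horiguchi,
Murai, Precup and Tymoczko \cite{HHMPT}, and the deletion--restriction proof
follows Angarone, Commins, Karn, Murai and Rhoades \cite{ACKMR}. The lower bound
is Gordon's argument, carried out in a weight basis in the spirit of Cherednik
\cite{ChDiag} and Griffeth \cite{Griffeth}. The operators on that basis, and the
idea of tracking supports in the Bruhat order, are those of \cite{CO}.

There are five further sections. Section~\ref{sec:comb} collects the
combinatorics, and Section~\ref{sec:hess} studies the rings that will turn out to
be the $G_\ba$. Section~\ref{sec:cher} constructs the module that gives the lower
bound. In Section~\ref{sec:double} we prove parts b) and c) of Theorem B, and in
Section~\ref{sec:geo} the geometric statements.

\section{Combinatorial notation and preliminaries}\label{sec:comb}

We write $[n]=\{1,\dots,n\}$ and $N=\binom n2$. The unit vectors of $\Z^n$ are
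$\mathbf e_i$, and $\mathbf 1_C$ is the indicator vector of $C\subset[n]$.

\subsection{The descent order}
The descent order is total, and each composition has finitely many predecessors.
Two properties are immediate from the definition.
\begin{enumerate}[(D1)]
\item If $b_j\leq a_j$ for all $j$, then $\bb\leq_{des}\ba$.
\item If $a_i\geq a_j+2$, or if $a_i=a_j+1$ and $i<j$, then
$\ba-\mathbf e_i+\mathbf e_j<_{des}\ba$.
\end{enumerate}

\subsection{Schedules}\label{sec:sched}
The \emph{runs} of $\tau\in S_n$ are its maximal increasing blocks of consecutive
entries. The entry of $\majt(\tau)$ in position $m$ is the number of runs that
come after the run containing $m$. The number $\sch_i(\tau)$ counts the entries
larger than $\tau_i$ in its own run, and the entries smaller than $\tau_i$ in the
next run. For this count the last run is followed by an extra run $(0)$.

It is convenient to read these numbers off an arbitrary composition $\ba$. Define
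\emph{keys}
\[
\kappa_j=j-na_j\quad(j\in[n]),\qquad \kappa_{n+1}=n+\tfrac12 ,
\]
which are distinct modulo $n$. For $m\in[n]$ let
\[
A_m=\{l\in[n+1]:\kappa_m<\kappa_l<\kappa_m+n\}.
\]
Thus $l\in[n]$ belongs to $A_m$ when $a_l=a_m$ and $l>m$, or when $a_l=a_m-1$ and
$l<m$. The index $n+1$ belongs to $A_m$ when $a_m=0$. Let $\tau\in S_n$ list
$[n]$ by increasing key, and put $\tau_{n+1}=n+1$. Then
\begin{equation}\label{eq:h}
A_{\tau_i}=\{\tau_{i+1},\dots,\tau_{h(i)}\}
\end{equation}
for a weakly increasing function $h:[n]\to[n+1]$ with $h(i)\geq i$.

\begin{lemma}\label{lem:sched}
The sets $A_m$ are all nonempty if and only if $\ba=\majt(\sigma)$ for some
$\sigma\in S_n$. In that case $\sigma=\tau$ and $h(i)-i=\sch_i(\tau)$.
\end{lemma}

\begin{proof}
The word $\tau$ lists the level sets of $\ba$ from the highest level down, each
in increasing order. The set $A_m$ can be empty only if $m$ is the largest
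element of a level $c\geq1$. It is then nonempty exactly when level $c-1$
contains an element smaller than $m$. So all $A_m$ are nonempty exactly when the
occupied levels are $0,1,\dots,k$ for some $k$ and are the runs of $\tau$, that
is, when $\ba=\majt(\tau)$. If $\ba=\majt(\sigma)$, the level sets are the runs
of $\sigma$, so $\sigma=\tau$. The last claim is the definition of $\sch_i$, with
$n+1$ in the role of the extra run.
\end{proof}

\subsection{Restricted permutations}
Let $\What$ be the group of bijections $w:\Z\to\Z$ with $w_{i+n}=w_i+n$. The
affine symmetric group $W\subset\What$ is defined by
$w_1+\dots+w_n=\binom{n+1}2$. It contains $S_n$ and has simple reflections $s_i$,
$i\in\Z/n$. Let $\rho\in\What$ be the shift $i\mapsto i+1$, and let $\psi_i$ add
$n$ to the integers congruent to $i$ and fix the others. The group $\What$ is
generated by $S_n$ and $\rho$, and it is the semidirect product of $S_n$ with the
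lattice generated by $\psi_1,\dots,\psi_n$.

Each coset $\langle\rho\rangle w$ has one element in $W$, and one element $w^+$
with $\min(w^+_1,\dots,w^+_n)=1$. Define the level vector and the \emph{index} by
\[
\lev(w)=\big(\lfloor(w_j-1)/n\rfloor\big)_{j\in[n]},\qquad \indt(w)=\lev(w^+).
\]
Call $w$ \emph{restricted} if there are no integers $i<j$ with $w_i-w_j=n+1$.
This property is invariant under multiplication by $\rho$ on either side. Since
$s_i$ only reverses the order of adjacent positions,
\begin{equation}\label{eq:swap}
\text{for restricted $w$,}\qquad
ws_i\text{ is restricted}\iff w_{i+1}-w_i\neq n+1 .
\end{equation}
Let $\Res\subset W$ be the set of restricted elements, and let $\Res(\ba)$
consist of those of index $\ba$.

Suppose $\indt(w)=\ba$. Then $(w^+)^{-1}(r)=\kappa_{j_r}$ for $r\in[n]$, where
$j_1\cdots j_n$ is a permutation of $[n]$. Put $j_0=n+1$. In this way $\Res(\ba)$
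is identified with the set of words $j_0j_1\cdots j_n$ satisfying
\begin{equation}\label{eq:word}
\kappa_{j_{r+1}}>\kappa_{j_r}-n\qquad(0\leq r<n).
\end{equation}
Indeed, the case $r=0$ says that $a_{j_1}=0$, which is the normalization of
$w^+$. The other cases say that $(w^+)^{-1}(r+n+1)>(w^+)^{-1}(r)$, and for $r=n$
this last inequality is automatic.

For $r\geq1$, condition \eqref{eq:word} says that $a_{j_{r+1}}\leq a_{j_r}+1$,
with equality only if $j_{r+1}>j_r$. So these words are the parking functions,
written as Dyck paths with area sequence $(a_{j_r})$ and labels $j_r$, and
$|\Res|=(n+1)^{n-1}$. Let $\dinv(w)$ be the number of pairs $(m,l)$ such that
$l\in A_m$ and $l$ stands to the right of $m$ in the word of $w$.

\begin{lemma}[cf.\ \cite{HL,Hikita,GMV}]\label{lem:count}
For every composition $\ba$ we have
\[
\sum_{w\in\Res(\ba)}q^{\dinv(w)}=\prod_{m=1}^n\big[\,|A_m|\,\big]_q .
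\]
Moreover, every $w\in\Res$ satisfies
\[
\#\{(i,j):i\in[n],\ j>i,\ 0<w_i-w_j\leq n\}=N-\dinv(w).
\]
\end{lemma}

\begin{proof}
Deleting the letter with the smallest key preserves \eqref{eq:word}. So each word
is built uniquely from the letter $n+1$ by inserting letters in order of
decreasing key. The letter $m$ must go immediately after an element of $A_m$, and
any element will do. The choices contribute $0,1,\dots,|A_m|-1$ to $\dinv$.

For the second claim, consider pairs of values $k<k'<k+n$ of $w^+$, up to
translation by $n$. They are $(r,r')$ and $(r',r+n)$ for $1\leq r<r'\leq n$. Put
$m=j_r$ and $l=j_{r'}$. The first pair is inverted when $\kappa_l<\kappa_m$, and
the second when $\kappa_l>\kappa_m+n$. So neither is inverted if $l\in A_m$, and
exactly one is inverted otherwise.
\end{proof}

The next lemma is used only in Section~\ref{sec:geo}. Extend the Bruhat order to
$\What$ by letting $\rho^ku\leq_{bru}\rho^kv$ when $u\leq_{bru}v$ in $W$. We use
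the standard criterion \cite[Theorem 8.3.7]{BB}: if $u\leq_{bru}v$, then
$u[i,k]\leq v[i,k]$ for all integers $i,k$, where
$v[i,k]=\#\{j\leq i:v_j>k\}$.

\begin{lemma}\label{lem:bruhat}
Suppose that $u\leq_{bru}v$ and that $\ba=\lev(v)$ has nonnegative entries. Then
$\indt(\sigma u)\leq_{des}\ba$ for every $\sigma\in S_n$.
\end{lemma}

\begin{proof}
Let $\bb=\lev(u)=\lev(\sigma u)$, which has the same sum as $\ba$. For
$0\leq i\leq n$,
\[
v[i,cn]=\sum_j\max(a_j-c,0)+\#\{1\leq j\leq i:a_j\geq c\},
\]
and likewise for $u$ and $\bb$. Taking $i=c=0$ shows that $\bb$ has nonnegative
entries. Hence $\indt(\sigma u)\leq\bb$ entrywise, and by (D1) it suffices to
exclude $\bb>_{des}\ba$. If $\sort(\bb)>_{lex}\sort(\ba)$, the criterion fails
for $i=0$ and $c$ the entry of $\sort(\ba)$ at the first difference. If the
rearrangements agree and $b_i>a_i$ at the first difference, it fails for this $i$
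and $c=b_i$.
\end{proof}

\section{Hessenberg algebras}\label{sec:hess}

In this section $\bu=(u_1,\dots,u_n)$ are variables, $u_{n+1}=0$, and any
$n\geq0$ is allowed.

\begin{defn}
A \emph{pattern} $E$ consists of positive weights $c_1,\dots,c_n$ and sets
$E_i\subset\{i+1,\dots,n+1\}$, $i\in[n]$, such that
$E_{i-1}\subset E_i\cup\{i\}$. Let $J(E)\subset\C[\bu]$ be the ideal generated by
the sums
\begin{equation}\label{eq:gens}
\sum_{j\leq i}c_jP(u_j),
\end{equation}
where $i\in[n]$ and $P\in\C[\bu][\xi]$ is divisible by
$\prod_{l\in E_i}(\xi-u_l)$. Put $H(E)=\C[\bu]/J(E)$ and $d(E)=\prod_i|E_i|$.
\end{defn}

The weights serve only to make the induction work. Call $(r,l)$ a \emph{corner}
if $l\in E_r\setminus E_{r-1}$, where $E_0=\emptyset$. Then $l\in E_i$ precisely
for $r\leq i<l$. A corner determines two smaller patterns.
\begin{itemize}
\item The \emph{deletion} $E'$ is obtained by removing $l$ from $E_r$.
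\item The \emph{restriction} $E''$ is indexed by $[n]\setminus\{r\}$. It is
obtained by discarding $E_r$, replacing $r$ by $l$ in each set that contains $r$,
and, if $l\leq n$, replacing $c_l$ by $c_l+c_r$.
\end{itemize}
The nesting condition for $E''$ holds across the gap because
$E''_{r-1}\subset E_r$. No set contains both $r$ and $l$, so $|E''_i|=|E_i|$ for
$i\neq r$. Therefore $d(E)=d(E')+d(E'')$.

\begin{lemma}\label{lem:delres}
Multiplication by $u_r-u_l$ induces a map $H(E')\to H(E)$, whose cokernel is a
quotient of $H(E'')$.
\end{lemma}

\begin{proof}
The generators of $J(E')$ with $i\neq r$ lie in $J(E)$. For $i=r$ we have
\[
(u_r-u_l)\sum_{j\leq r}c_jP(u_j)
=\sum_{j\leq r}c_j(u_j-u_l)P(u_j)-\sum_{j\leq r-1}c_j(u_j-u_r)P(u_j).
\]
Both sums on the right lie in $J(E)$, the second because
$E_{r-1}\subset E'_r\cup\{r\}$. So the map is well defined.

The cokernel is computed by substituting $u_r=u_l$ in $J(E)$. For $i\neq r$, this
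turns the generators \eqref{eq:gens} into the generators of $J(E'')$. Indeed, for
$i<r$ there is no term $j=r$. For $r<i<l$ that term vanishes, as $l\in E_i$. For
$i\geq l$ it merges with the term $j=l$.
\end{proof}

\begin{prop}[cf.\ \cite{HHMPT,ACKMR}]\label{prop:hess}\leavevmode
\begin{enumerate}[a)]
\item The $d(E)$ monomials $\bu^\bk$ with $0\leq k_i<|E_i|$ span $H(E)$.
\item If all weights are $1$, these monomials are a basis, and multiplication by
\[
f_E=\prod_{i=1}^n\ \prod_{i<l\leq n+1,\ l\notin E_i}(u_i-u_l)
\]
is an isomorphism from $H(E)$ onto the ideal $(f_E)\subset R_n(\bu)$.
\end{enumerate}
\end{prop}

\begin{proof}
a) Use induction on $\sum_i|E_i|$. The case $n=0$ is trivial. If some $E_i$ is
empty, then $P=1$ gives a nonzero constant in $J(E)$, so $H(E)=0$. Otherwise
$E_n=\{n+1\}$. Let $r$ be minimal with $n+1\in E_r$, and apply
Lemma~\ref{lem:delres} to the corner $(r,n+1)$. By induction, the listed
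monomials with $k_r\geq1$ span $u_rH(E)$, and those with $k_r=0$ span
$H(E)/u_rH(E)$.

b) First let $E_i=\{i+1,\dots,n+1\}$ for all $i$. Each generator then equals
$\sum_{j\leq n}P(u_j)$ for some $P$ with $P(0)=0$, and all power sums occur. So
$H(E)=R_n(\bu)$, of dimension $n!=d(E)$.

Next, suppose that $\dim H(E)=d(E)$ and that $(r,l)$ is a corner. By a) and
Lemma~\ref{lem:delres},
\[
d(E)\leq\dim\,(u_r-u_l)H(E)+\dim H(E'')\leq\dim H(E')+d(E'')\leq d(E')+d(E'').
\]
Equality must hold throughout. Thus $H(E')\to H(E)$ is injective and
$\dim H(E')=d(E')$. Finally, any pattern is reached from the full one by deleting
corners: remove the surplus elements of $E_1$, then those of $E_2$, and so on.
The composite of the resulting injections is multiplication by $f_E$.
\end{proof}

\section{Cherednik operators and the lower bound}\label{sec:cher}

\subsection{The operators}
Let $\widetilde V$ be the vector space with a basis vector $[w]$ for each coset
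$\langle\rho\rangle w\subset\What$. Put $\bar w=(w_1+\dots+w_n)/n$, and define
\begin{equation}\label{eq:ops}
\begin{gathered}
X_i[w]=(w_i-\bar w)[w],\qquad [w]*\rho=[w\rho],\\
[w]*s_i=[ws_i]+\frac{n+1}{w_{i+1}-w_i}\big([w]-[ws_i]\big).
\end{gathered}
\end{equation}
The operators $*\rho$ and $*s_i$ define a right action of $\What$. To see this,
view $[w]$ as evaluation at $(w_1,\dots,w_n)$ on translation-invariant
polynomials $f(\xi_1,\dots,\xi_n)$. These functionals are linearly independent,
and the transposed operators are
\[
f\mapsto f(\xi_2,\dots,\xi_n,\xi_1+n),\qquad
f\mapsto s_if+(n+1)\frac{f-s_if}{\xi_{i+1}-\xi_i},
\]
where $\xi_{i+n}=\xi_i+n$. These are the shift and the degenerate
Demazure--Lusztig operators. It is standard, and a direct check, that they
satisfy the defining relations of $\What$ \cite{ChBook}. We need nothing else
about Cherednik algebras.

Put $Z_iv=v*\psi_i$; these operators commute. From \eqref{eq:ops} we find that
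$(X_{s_i(j)}v)*s_i-X_j(v*s_i)$ is a scalar multiple of $v$, and that
$(X_{j+1}v)*\rho=(X_j+1)(v*\rho)$, where $X_{j+n}=X_j+n$. Hence, if $g\in\What$
has image $\bar g\in S_n$,
\begin{equation}\label{eq:comm}
(X_{\bar g(j)}v)*g-X_j(v*g)\ \in\ v*\C\What\qquad(j\in[n]).
\end{equation}
Note also that the action of $\What$ preserves the sum of the coefficients of a
vector.

Let $V\subset\widetilde V$ be spanned by the $[w]$ with $w\in\Res$. By
\eqref{eq:swap}, the coefficient of $[ws_i]$ in $[w]*s_i$ vanishes exactly when
$ws_i$ leaves $\Res$. So $V$ is stable under all the operators. It contains
\[
\delta=\sum_{\sigma\in S_n}\sgn(\sigma)[\sigma].
\]

\begin{lemma}\label{lem:V}\leavevmode
\begin{enumerate}[a)]
\item The sign representation of $S_n$ occurs exactly once in $V$, and is spanned
by $\delta$.
\item The vector $\delta$ generates $V$ under the $X_i$ and $\What$.
\end{enumerate}
\end{lemma}

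\begin{proof}
a) The operator $*s_i$ preserves the plane spanned by $[w]$ and $[ws_i]$, and
negates $[w]-[ws_i]$. It has no other $(-1)$-eigenline in this plane, because it
preserves the sum of coefficients. So $v=\sum c_w[w]$ transforms by the sign if
and only if $c_{w\sigma}=\sgn(\sigma)c_w$ for all $\sigma\in S_n$. If such a $v$
lies in $V$ and $c_w\neq0$, then every element of $wS_n$ is restricted.

Suppose $\ba=\indt(w)\neq0$. The sequence $a_{j_1},a_{j_2},\dots$ starts at $0$
and rises by at most one at each step, so $a_{j_{r+1}}=a_{j_r}+1$ for some $r$.
Then $w_{j_{r+1}}-w_{j_r}=n+1$, and some element of $wS_n$ is not restricted.
Hence $\indt(w)=0$, which means $w^+\in S_n$. So $v\in\C\delta$.

b) The $X_i$ have distinct joint eigenvalues on the basis, so the submodule $M$
generated by $\delta$ is spanned by basis vectors. In particular it contains
$[1]$. Given $w\in\Res$ with $w\neq1$, choose $i\in\Z$ with $w_i>w_{i+1}$. Then
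$u=ws_i$ is shorter than $w$, and is restricted by \eqref{eq:swap}. By induction
$[u]\in M$. The coefficient of $[w]$ in $[u]*s_i$ is
$1-(n+1)/(w_i-w_{i+1})$, which is nonzero since $w$ is restricted. So $[w]\in M$.
\end{proof}

\subsection{The associated graded module}
Let $V_e$ be the span of the vectors $f(X)(\delta*g)$ with $\deg f\leq e$ and
$g\in\What$. By \eqref{eq:comm} each $V_e$ is stable under $\What$, and by
Lemma~\ref{lem:V} their union is $V$. On $\gr V=\bigoplus_eV_e/V_{e-1}$ the
operators $X_i$, of degree one, commute with the $Z_j$, of degree zero. So
$\C[\bx,\by]$ acts on $\gr V$ by $x_i=X_i$ and $y_i=Z_i-1$.

\begin{prop}[cf.\ \cite{Gordon}]\label{prop:lower}
The map $f\mapsto f\delta$ induces a surjection $DR_n\to\gr V$.
\end{prop}

\begin{proof}
Since $S_n$ preserves $\C\delta$ and $V$ is finite-dimensional, we have
$V_0=\C[Z^{\pm1}]\delta=\C[Z]\delta$. So $\delta$ generates $\gr V$, and it
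remains to show that $p_{r,s}\delta=0$ in $\gr V$ for $(r,s)\neq(0,0)$.

The group $S_n$ permutes the $x_i$ and $y_i$ diagonally, by \eqref{eq:comm}. So
$p_{r,s}\delta$ transforms by the sign, and it has degree $r$. As
$\gr V\cong V$ over $S_n$, Lemma~\ref{lem:V} shows that $p_{r,s}\delta=0$ if
$r\geq1$, and that $p_{0,s}\delta=c\delta$ for a scalar $c$. Then $p_{0,s}$ acts
on the cyclic module $\gr V$ by $c$, so $\sum_i(Z_i-1)^s-c$ is nilpotent on $V$.
The sum of coefficients is a nonzero functional on $V$, and is an eigenvector of
the transpose of this operator with eigenvalue $-c$. Hence $c=0$.
\end{proof}

\section{Double coinvariants}\label{sec:double}

\subsection{Straightening in the descent order}
We begin by proving \eqref{eq:key}. Write $y_C=\prod_{j\in C}y_j$, and let
$e_k(\by_S)$ be the elementary symmetric polynomial in the $y_j$ with $j\in S$.

\begin{lemma}\label{lem:key}
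Let $S\subset[n]$, and let $P\in\C[\bx][\xi]$ satisfy $P(x_l)=0$ for all
$l\in[n]\setminus S$. Then for every $k\geq1$,
\[
\sum_{C\subset S,\ |C|=k}y_C\sum_{j\in C}P(x_j)\in I.
\]
\end{lemma}

\begin{proof}
The expression equals
\[
\sum_{j\in S}P(x_j)\,y_j\,e_{k-1}(\by_{S\setminus\{j\}})
=\sum_{s=1}^k(-1)^{s-1}e_{k-s}(\by_S)\sum_{j\in S}P(x_j)y_j^s .
\]
By hypothesis the inner sum may be extended to all $j\in[n]$. It is then a
$\C[\bx]$-linear combination of the $p_{r,s}$, with $s\geq1$.
\end{proof}

Fix any composition $\ba$, with $\kappa_j$, $A_m$, $\tau$ and $h$ as in
Section~\ref{sec:sched}. Put $x_{n+1}=0$ and
$T_m=\{j\in[n]:\kappa_j\leq\kappa_m\}$.

\begin{prop}\label{prop:straighten}
If $m\in[n]$ and $P\in\C[\bx][\xi]$ is divisible by
$\prod_{l\in A_m}(\xi-x_l)$, then
\[
\Big(\sum_{j\in T_m}P(x_j)\Big)\by^\ba\in F_{<\ba}.
\]
\end{prop}

\begin{proof}
Write $T=T_m$. If $a_m=0$, then $T\sqcup A_m=[n+1]$. In this case
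$\sum_{j\in T}P(x_j)=\sum_{j=1}^nP(x_j)$ and $P(0)=0$, so the sum already lies in
$I$.

Suppose $a_m\geq1$, so that $a_j\geq1$ for all $j\in T$. Apply
Lemma~\ref{lem:key} with $S=[n]\setminus A_m$ and $k=|T|$, and multiply by
$\by^{\ba-\mathbf 1_T}$. In $DR_n$ we obtain
\[
\sum_{C\subset S,\ |C|=|T|}\Big(\sum_{j\in C}P(x_j)\Big)
\by^{\ba-\mathbf 1_T+\mathbf 1_C}=0 .
\]
The term $C=T$ is the element in question. It suffices to show that
$\ba-\mathbf 1_T+\mathbf 1_C<_{des}\ba$ for every other $C$.

Match the elements $i\in T\setminus C$ with the elements $j\in C\setminus T$ in
any way. Since $j$ lies in neither $T$ nor $A_m$, each pair satisfies
\[
\kappa_j>\kappa_m+n\geq\kappa_i+n,\qquad\text{that is,}\qquad
n(a_i-a_j-1)>i-j .
\]
So either $a_i\geq a_j+2$, or $a_i=a_j+1$ and $i<j$. The pairs are disjoint, so
we may subtract the vectors $\mathbf e_i-\mathbf e_j$ one at a time. By (D2),
each step goes strictly down.
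\end{proof}

\begin{ex}
Let $\ba=(1,0,1)$, so that $\tau=(1,3,2)$ and $A_1=\{3\}$, $A_3=\{2\}$,
$A_2=\{4\}$. For $m=1$ and $m=3$ the proof gives the following identities in
$DR_3$:
\[
(x_1-x_3)\,y_1y_3=-(x_2-x_3)\,y_2y_3,\qquad (x_1+x_3-2x_2)\,y_1y_3=0 .
\]
Together with $x_1+x_2+x_3=0$, they show that $y_1y_3$ spans $G_\ba$.
\end{ex}

\subsection{Proof of Theorem B, parts b) and c)}
Let $E^\ba$ be the pattern with $E^\ba_i=\{i+1,\dots,h(i)\}$ and all weights $1$,
in the variables $u_i=x_{\tau_i}$. By \eqref{eq:h},
Proposition~\ref{prop:straighten} says that multiplication by $\by^\ba$ induces a
surjection of $\C[\bx]$-modules
\begin{equation}\label{eq:surj}
H(E^\ba)\longrightarrow G_\ba .
\end{equation}
By Proposition~\ref{prop:hess} and Lemma~\ref{lem:count},
$\dim H(E^\ba)=\prod_m|A_m|=|\Res(\ba)|$. Using Proposition~\ref{prop:lower}, we
get
\[
|\Res|=\dim V\leq\dim DR_n=\sum_\ba\dim G_\ba\leq\sum_\ba|\Res(\ba)|=|\Res| .
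\]
So every map \eqref{eq:surj} is an isomorphism, and so is $DR_n\to\gr V$.

By Lemma~\ref{lem:sched}, $H(E^\ba)=0$ unless $\ba=\majt(\tau)$, in which case
$|E^\ba_i|=\sch_i(\tau)$. In that case $f_{E^\ba}=f_\tau$, because
$n+1\notin E_i^\ba$ exactly when $\tau_i$ is not in the last run. Parts b) and c)
are now Proposition~\ref{prop:hess} b), and the Corollary follows. \qed

\medskip
For use below, we record two consequences of this proof and of
Lemma~\ref{lem:count}:
\begin{equation}\label{eq:dims}
\begin{aligned}
\dim V_e&=\#\{w\in\Res:\dinv(w)\leq e\},\\
\dim F_\ba&=\#\{w\in\Res:\indt(w)\leq_{des}\ba\}.
\end{aligned}
\end{equation}

\section{Geometry of the descent filtration}\label{sec:geo}

\subsection{The affine Springer fiber}
Consider chains $L_\bullet$ of $\C[[\varpi^n]]$-lattices in $\C((\varpi))$ with
$L_i\supset L_{i+1}$, $\dim L_i/L_{i+1}=1$ and $L_{i+n}=\varpi^nL_i$. The affine
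flag variety $\Fl$ consists of the chains in which $L_1$ has relative index zero
with respect to $\varpi\C[[\varpi]]$. It carries line bundles
$\cL_i=L_i/L_{i+1}$. The affine Springer fiber $\Sp$ is the projective variety of
chains that are stable under $\gamma=\varpi^{n+1}$.

The torus $U=\C^*$ acts by scaling $\varpi$. Its fixed points are the chains
$L^w_\bullet$, $w\in W$, where $L^w_i$ is topologically spanned by the
$\varpi^{w_j}$ with $j\geq i$. The weight of $\cL_i$ at $L^w_\bullet$ is $w_i$.
Let $X_w^\circ$ be the Schubert cell through $L^w_\bullet$, whose closure is
$\bigcup_{u\leq_{bru}w}X_u^\circ$. Put $Y_w^\circ=X_w^\circ\cap\Sp$. We quote two
standard facts.

\smallskip
\emph{Paving} \cite{LS,GKM,GMV}. The set $Y^\circ_w$ is nonempty exactly when
$w\in\Res$. It is then an affine space, whose dimension is the number of pairs
$i<j$ with $i\in[n]$ and $0<w_i-w_j<n+1$. By Lemma~\ref{lem:count}, this number
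is $N-\dinv(w)$.

\smallskip
\emph{Localization} \cite{Brion,Graham}. Write $H_U^*(pt)=\C[\epsilon]$. Let $Y$
be a projective $U$-variety paved by $U$-stable affine cells, each containing one
fixed point. Then $\hbm^U_*(Y)$ is free over $\C[\epsilon]$ on the classes of the
cell closures, and its reduction modulo $\epsilon$ is $\hbm_*(Y)$. Once
$\epsilon$ is inverted, the fixed points form a basis. The class of a closed
$U$-stable subvariety involves only the fixed points that it contains.

\smallskip
We may therefore regard $\hbm_*^U(\Fl)$ as a submodule of
$\widetilde V[\epsilon^{\pm1}]$, and $\hbm^U_*(\Sp)$ as a submodule of
$V[\epsilon^{\pm1}]$. The closure $Y_w$ of $Y_w^\circ$ has class
$\epsilon^{\dinv(w)-N}B_w$, where the vectors $B_w$ form a basis of $V$. Put
\[
V'_e=\{v\in V:\epsilon^{e-N}v\in\hbm^U_*(\Sp)\}
=\operatorname{span}\{B_w:\dinv(w)\leq e\}.
\]
Then $V'_e/V'_{e-1}=\hbm_{2(N-e)}(\Sp)$, with $B_w$ corresponding to $[Y_w]$.

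The chains with $L_1=\varpi\C[[\varpi]]$ form the finite flag variety, which is
contained in $\Sp$. Its equivariant class is
$\epsilon^{-N}\sum_{\sigma\in S_n}[\sigma]/\prod_{i<j}(\sigma_i-\sigma_j)$. So
$\delta\in V'_0$, and $\delta$ represents a nonzero multiple of $\Delta_n$.

\subsection{Commuting variables}
The following lemma is the Springer action \cite{Lusztig,OY} in the fixed point
basis.

\begin{lemma}\label{lem:springer}
The operators $\epsilon X_i$, $*\rho$ and $*s_i$ preserve $\hbm_*^U(\Fl)$ and
$\hbm^U_*(\Sp)$.
\end{lemma}

\begin{proof}
The first is the cap product with $c_1^U(\cL_i)-\frac{n+1}2\epsilon$. The second
is the pushforward along the automorphism
$L_\bullet\mapsto\varpi^{-1}L_{\bullet+1}$, which preserves $\Sp$ and sends
$L^w_\bullet$ to $L_\bullet^{\rho^{-1}w\rho}$.

For the third, let $p$ be the $\mathbb P^1$-bundle on $\Fl$ that forgets the
$L_j$ with $j\equiv i+1\pmod n$. Localization on a fiber gives
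\begin{equation}\label{eq:pushpull}
p^*p_*[w]=\frac{[w]-[ws_i]}{(w_i-w_{i+1})\epsilon}.
\end{equation}
On $p^{-1}(p(\Sp))$ the operator $\gamma$ acts on $L_i/L_{i+2}$. It therefore
induces a map $\cL_{i+1}\to\cL_i$ of weight $n+1$, whose zero locus is $\Sp$. The
localized Euler class of this section \cite[\S14.1]{Fulton} is a map
\[
\hbm^U_*\big(p^{-1}(p(\Sp))\big)\to\hbm^U_{*-2}(\Sp),
\]
which on fixed points is multiplication by $\epsilon(X_i-X_{i+1}-n-1)$. Applying
this multiplication to \eqref{eq:pushpull} gives $[w]+[w]*s_i$. Hence $1+*s_i$
preserves $\hbm_*^U(\Sp)$, and the same formula shows that it preserves
$\hbm_*^U(\Fl)$.
\end{proof}

Let $x_i$ and $z_i$ be the reductions of $\epsilon X_i$ and $Z_i$ modulo
$\epsilon$, acting on $\hbm_*(\Fl)$ and on $\hbm_*(\Sp)$. Put $y_i=z_i-1$. These
operators commute by \eqref{eq:comm}, and they are compatible with $\iota_*$. By
\eqref{eq:pushpull} we have $[w]*s_i=[ws_i]-(n+1)\epsilon\,p^*p_*[w]$. So on
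$\hbm_*(\Fl)$ the operator $z_i$ is induced by $w\mapsto\rho^{-1}w\psi_i$, and
$x_i=c_1(\cL_i)$. Up to the sign convention for Chern classes, these are the
operators defined in the section on commuting variables in \cite{CO}.

\begin{proof}[Proof of Theorem A a)]
By Lemma~\ref{lem:springer}, the group $\What$ preserves $V'_e$, and
$X_iV'_e\subset V'_{e+1}$. Since $\delta\in V'_0$, it follows that
$V_e\subset V'_e$. These spaces have the same dimension by \eqref{eq:dims}. Hence
$\hbm_*(\Sp)=\gr V$ as $\C[\bx,\by]$-modules, and we showed in
Section~\ref{sec:double} that $f\mapsto f\delta$ is an isomorphism
$DR_n\to\gr V$.
\end{proof}

\subsection{Proof of Theorem B, part a)}\label{sec:geoproof}
By definition, $Y(\ba)$ is the union of the cells $Y_w^\circ$ with
$\indt(w)\leq_{des}\ba$. Lemma~\ref{lem:bruhat}, applied with $v=w^+$, shows that
it is closed. So $\hbm_*(Y(\ba))$ is the subspace of $\hbm_*(\Sp)$ with basis the
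corresponding classes $[Y_w]$.

Let $V(\ba)\subset V$ be spanned by the $[w]$ with $\indt(w)\leq_{des}\ba$. The
corresponding $B_w$ lie in $V(\ba)$, so they form a basis of it. Therefore the
image of $V(\ba)\cap V_e$ in $V_e/V_{e-1}$ is $\hbm_{2(N-e)}(Y(\ba))$.

We claim that $Z^\bb\delta\in V(\bb)$ for every composition $\bb$. The element
$v=\psi_1^{b_1}\cdots\psi_n^{b_n}$ has $\lev(v)=\bb$. Write it as a reduced word
times a power of $\rho$. By \eqref{eq:ops} and the subword property,
$[\sigma]*v$ is a combination of vectors $[\sigma u]$ with $u\leq_{bru}v$. The
claim now follows from Lemma~\ref{lem:bruhat}.

By (D1) we also have $(Z-1)^\bb\delta\in V(\bb)$, and the $X_i$ act diagonally.
So $X^\bk(Z-1)^\bb\delta$ lies in $V(\ba)\cap V_{|\bk|}$ whenever
$\bb\leq_{des}\ba$. This says that $F_\ba\Delta_n\subset\hbm_*(Y(\ba))$. The two
sides have the same dimension by \eqref{eq:dims}, which completes the proof of
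Theorem B. \qed

\subsection{Proof of Theorem A, part b)}
For $k\geq1$ let $\pi_k=k!\operatorname{ch}_k(L_1-\varpi\C[[\varpi]])$, a Chern
character class of a virtual bundle on $\Fl$. The $\pi_k$ generate the cohomology
of the affine Grassmannian \cite{Bott}, so together with the $x_i$ they generate
$H^*(\Fl)$. Since $L_{n+1}\cong L_1$, we have $\sum_ix_i^k=0$ in $H^*(\Fl)$.

By the projection formula, $\pi_k$ commutes with $*s_1,\dots,*s_{n-1}$. Its
pullback under $L_\bullet\mapsto\varpi^{-1}L_{\bullet+1}$ is $\pi_k-x_1^k$. As
$\psi_1\in\rho S_n$, we get $\pi_kz_1=z_1(\pi_k-x_1^k)$, and by symmetry the same
holds with any index $i$ in place of $1$. So on $\hbm_*(\Fl)$,
\[
[\pi_k,f]=-D_kf,\qquad D_k=\sum_ix_i^k(1+y_i)\partial_{y_i},\qquad
f\in\C[\bx,\by].
\]
The derivation $D_k$ preserves $I$, because
$D_kp_{r,s}=s(p_{r+k,s}+p_{r+k,s-1})$.

Let $\deg$ be the projection of $\hbm_*(\Fl)$ to $\hbm_0(\Fl)=\C$. The $z_i$
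preserve degrees and act trivially on $\hbm_0$, so
$\deg(fv)=\deg(f(\bx,0)v)$. This vanishes for $f\in I$. Thus
$I\cdot\hbm_*(\Fl)$ is stable under cap product with $H^*(\Fl)$ and is killed by
$\deg$. It is therefore zero, and $DR_n$ acts on $\hbm_*(\Fl)$. (The proof of
Lemma~\ref{lem:springer} works with any $m>0$ prime to $n$ in place of $n+1$, and
gives the same operators modulo $\epsilon$. So the image of $\hbm_*(\Sp_{n,m})$
is a submodule as well.)

For injectivity we quote Haiman's operator theorem \cite[\S4]{Haiman}. It states
that the orthogonal complement $I^\perp\subset\C[\bx,\by]$, for the pairing by
differentiation, is generated from the Vandermonde determinant
$\prod_{i<j}(x_i-x_j)$ by the operators $\partial_{x_i}$ and
$\sum_iy_i\partial_{x_i}^k$, $k\geq1$. Dually, an ideal of $DR_n$ is zero if it
is orthogonal to the Vandermonde determinant and stable under all
$\sum_ix_i^k\partial_{y_i}$.

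Let $K\subset DR_n$ be the annihilator of $\iota_*\Delta_n$. It is stable under
the $D_k$, because $\pi_k\Delta_n=0$. It is orthogonal to the Vandermonde
determinant, because $\deg(f\Delta_n)$ is the integral of $f(\bx,0)$ over the
finite flag variety, which is a nonzero multiple of that pairing. The
automorphism $y_i\mapsto e^{y_i}-1$ of $DR_n$ does not change $f(\bx,0)$, and it
turns $D_k$ into $\sum_ix_i^k\partial_{y_i}$. Hence $K=0$, and $\iota_*$ is
injective by part a). \qed

\end{document}
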